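\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Unique Mobility Edge for the Bichromatic Optical Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mobility edges, quasi-periodic Schr\"odinger operators, Anderson localization, tight-binding limit}

\begin{abstract}
We study the Schr\"odinger operator on the line whose potential is a sum of two incommensurate cosines. Assuming that the primary lattice is deep and that the secondary lattice is on the scale of the widths of the low bands, we prove for every Diophantine frequency and almost every phase that a single energy divides the whole spectrum: Anderson localization holds below it, and the spectrum is purely absolutely continuous above it. As the secondary lattice grows, this mobility edge crosses the low bands one at a time. Each crossing takes place asymptotically at the Aubry--Andr\'e coupling, but it occupies a nonempty interval of couplings, whose length we determine up to a factor of two.
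\end{abstract}

\maketitle

\section{Introduction}

Quasi-periodic Schr\"odinger operators are the basic one-dimensional models in which localized and extended states compete. The best understood example is the almost Mathieu operator, also known as the Aubry--Andr\'e model \cite{AA}. For Diophantine frequency and almost every phase, its spectrum changes from absolutely continuous to pure point at one value of the coupling, simultaneously at all energies \cite{J}. This transition was observed with cold atoms in two superposed standing waves of light \cite{Roati}. The Hamiltonian of such a \emph{bichromatic lattice} is the differential operator
\begin{equation}\label{eq:phys}
-\frac{d^2}{dx^2}+V_1\sin^2\pi x+\lambda\cos2\pi(\alpha x+\theta),
\end{equation}
and the Aubry--Andr\'e model is a formal approximation to its lowest band when $V_1$ is large.

The approximation is least reliable at the transition itself. Numerical work \cite{BGHH,BWPD,LLD} indicates that \eqref{eq:phys} has a \emph{mobility edge}, that is, an energy with localized states on one side and extended states on the other. The states are found to localize from the bottom of the spectrum upward, so that there is an \emph{intermediate phase} in which the lowest band contains states of both kinds. This phase has been detected experimentally \cite{Lu}. The problem we address is to derive this picture from \eqref{eq:phys}.

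For potentials made of two cosines, the two ends of the spectrum have long been understood. Fr\"ohlich, Spencer and Wittwer \cite{FSW} proved localization near the bottom at large coupling, and Eliasson \cite{E} proved absolute continuity at high energy. Binder, Kinzebulatov and Voda \cite{BKV} obtained localization for almost every frequency wherever the Lyapunov exponent is positive. These results do not say where, or how often, the spectral type changes. The closest earlier work is that of Fedotov and Klopp \cite{FK}, who treated the adiabatic limit $\alpha\to0$ through the asymptotics of a monodromy matrix. They found asymptotic mobility edges between regions of singular and of mostly absolutely continuous spectrum. Sharp mobility edges are known for discrete operators, notably for specially structured models whose Lyapunov exponent has a closed form \cite{WXYZZ}; see also \cite{A15,BK} for coexistence of spectral types. No closed form is available for \eqref{eq:phys}.

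In this paper we establish the predicted picture for deep primary lattices, at all energies. Our framework is Avila's global theory \cite{A15}. We move the phase into the complex plane until the secondary potential is comparable to the spacing of the levels in a single well. There the monodromy matrix is nearly of rank one, and we can compute the Lyapunov exponent together with its derivative in the energy. The leading term of this derivative is the time needed to tunnel through one barrier. It has a definite sign, and it exceeds all other contributions by a logarithmic factor. Quantization of the acceleration then carries the result back to real phases without loss.

Section~\ref{sec:results} states the results, and Section~\ref{sec:tb} relates them to the tight-binding limit. The monodromy matrix is analyzed in Section~\ref{sec:mono} and the Lyapunov exponent in Section~\ref{sec:LE}. Sections~\ref{sec:loc} and~\ref{sec:ac} identify the spectral type on the two sides of the edge.

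\section{Model and Results}\label{sec:results}

\subsection{The bichromatic lattice}

Write $V_1=g^2/\pi^2$ and consider on $L^2(\R)$ the operator
\begin{equation}\label{eq:H}
H_\theta=-\frac{d^2}{dx^2}+g^2s(x)^2+\lambda\cos2\pi(\alpha x+\theta),\qquad s(x)=\frac{\sin\pi x}{\pi},
\end{equation}
where $g,\lambda>0$, $\alpha$ is irrational and $\theta\in\T=\R/\Z$. Its spectrum $\Sigma=\Sigma(\lambda)$ does not depend on $\theta$. We denote the Lyapunov exponent by $L(E)$ and the integrated density of states by $\cN(E)$. We write $\alpha\in\DC$ if there are $c,\tau>0$ with $\|j\alpha\|_\T\ge c|j|^{-\tau}$ for all integers $j\neq0$. \emph{Anderson localization} in a set means pure point spectrum there, with exponentially decaying eigenfunctions.

A single well has levels near $(2n+1)g$, and the tunneling action between neighboring wells is
\[
S=\int_0^1g\,s(x)\,dx=\frac{2g}{\pi^2}.
\]
For $n\ge0$ we set
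\begin{equation}\label{eq:defs}
I_n=\big[(2n+1)g-\sqrt g,\ (2n+1)g+\sqrt g\,\big],\qquad
\Sigma_n=\Sigma\cap I_n,\qquad
\lambda_n=\frac{4g\,(4S)^{n+1/2}}{\sqrt{2\pi}\,n!}\,e^{-S}.
\end{equation}
Throughout the paper, $K>0$ is fixed but arbitrary, and
\begin{equation}\label{eq:range}
0<\lambda\le g^Ke^{-S}.
\end{equation}
Since $\lambda_n\asymp g^{n+3/2}e^{-S}$, this range contains $\lambda_n$ for large $g$ whenever $n<K-\frac32$.

\subsection{The mobility edge}

Our main result describes the spectral type at all energies.

\begin{theorem}\label{thm:main}
Let $\alpha\in\DC$. There is $g_0$ such that for all $g\ge g_0$ and all $\lambda$ satisfying \eqref{eq:range}, there is an energy $E_c=E_c(\lambda)$ with the following properties for almost every $\theta$:
\begin{enumerate}[label={\rm(\alph*)}]
\item $H_\theta$ has Anderson localization in $(-\infty,E_c)$.
\item $H_\theta$ has purely absolutely continuous spectrum in $[E_c,\infty)$.
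\end{enumerate}
\end{theorem}

The second result locates $E_c$. Error terms refer to the limit $g\to\infty$.

\begin{theorem}\label{thm:phase}
Fix an integer $0\le n<K-\frac32$. For large $g$ there are couplings $\lambda_n^-<\lambda_n^+$ satisfying
\begin{equation}\label{eq:width}
\lambda_n^\pm=(1+o(1))\lambda_n,\qquad
1-o(1)\le\frac{g\,(\lambda_n^+-\lambda_n^-)}{\lambda_n^2\log g}\le2+o(1),
\end{equation}
and the energy $E_c$ in Theorem~\ref{thm:main} can be chosen so that the following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\lambda<\lambda_n^-$, then $\Sigma_n\subset[E_c,\infty)$. If $\lambda>\lambda_n^+$, then $\Sigma_n\subset(-\infty,E_c)$.
\item If $\lambda_n^-<\lambda<\lambda_n^+$, then $\min\Sigma_n<E_c<\max\Sigma_n$, and uniformly for $E\in\Sigma_n$,
\[
L(E)=(1+o(1))\,\frac{\log g}{2g}\,\max\{E_c-E,0\}.
\]
\item For uncountably many $\lambda\in(\lambda_n^-,\lambda_n^+)$, the spectrum accumulates at $E_c$ from both sides.
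\end{enumerate}
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item For $\lambda>\lambda_0^-$ both spectral types occur, and the type changes exactly once. As far as we know, a sharp mobility edge had not previously been proved for \eqref{eq:phys} at any choice of the parameters.
\item The threshold $g_0$ depends only on $K$ and on an upper bound for $|\alpha|$. It does not depend on the Diophantine constants.
\item By (b), the localization length $1/L(E)$ diverges at the edge with exponent one.
\item We do not compute $g_0$, and we make no claim about shallow lattices or about couplings beyond \eqref{eq:range}.
\end{enumerate}
\end{remark}

\section{Physical Background: The Tight-Binding Limit}\label{sec:tb}

Let $H^0=-d^2/dx^2+g^2s^2$, and let $B_0,B_1,\dots$ be its bands. The equation $H^0u=Eu$ is Mathieu's equation with parameter $q=(S/4)^2$. By the classical asymptotics \cite[(28.8.1), (28.8.2)]{DLMF}, for each fixed $n$,
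\begin{equation}\label{eq:bands}
\sup_{E\in B_n}|E-(2n+1)g|=O(1),\qquad |B_n|=(2+o(1))\lambda_n .
\end{equation}
A chain with nearest-neighbor hopping $J$ has bandwidth $4J$, and its Aubry--Andr\'e transition occurs at $\lambda=2J$. Hence $\lambda_n$ is the transition point predicted by the tight-binding approximation of the $n$-th band. Theorem~\ref{thm:phase} confirms this prediction, and it shows that the intermediate phase persists at every large finite depth.

For orientation, take $V_1=8E_R$, where $E_R=\pi^2$ is the recoil energy. The leading terms in \eqref{eq:width} give $2\lambda_0\approx0.15E_R$ and a relative width between $9\%$ and $18\%$. The window found numerically in \cite{LLD} at this depth is $0.14E_R<2\lambda<0.16E_R$.

From now on we fix an integer $N\ge K+5$ and take $g$ large. Since $\|H_\theta-H^0\|\le\lambda$, it follows from \eqref{eq:bands} that
\begin{equation}\label{eq:cover}
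\Sigma\subset I_0\cup\dots\cup I_{N-1}\cup\big[(2N+1)g-\sqrt g,\infty\big).
\end{equation}

\begin{lemma}\label{lem:hull}
Let $n<N$. Then $\Sigma_n\ne\emptyset$, the functions $a_n(\lambda)=\min\Sigma_n$ and $b_n(\lambda)=\max\Sigma_n$ are $1$-Lipschitz, and
\[
|B_n|-4\lambda^2/g\le b_n(\lambda)-a_n(\lambda)\le|B_n|+2\lambda .
\]
In particular, $a_n<b_n$.
\end{lemma}

\begin{proof}
The spectra at two couplings $\lambda,\lambda'\ge0$ are within Hausdorff distance $|\lambda-\lambda'|$, and the intervals in \eqref{eq:cover} are more than $g$ apart. This proves everything except the lower bound.

Let $E_0$ be an endpoint of $B_n$. Cut off the corresponding periodic or antiperiodic solution smoothly on scale $j$, and normalize it to obtain $u_j$. As $j\to\infty$ we have $\|(H^0-E_0)u_j\|\to0$. Also $\int|u_j|^2\cos2\pi(\alpha x+\theta)\,dx\to0$, because $\alpha\notin\Z$. Up to errors that vanish as $j\to\infty$, the spectral measure of $H_\theta-E_0$ in the state $u_j$ therefore has mean zero and second moment at most $\lambda^2$. Its part outside $\Sigma_n-E_0$ lies at distance at least $g$ from the origin, so this part has mass at most $\lambda^2/g^2$ and first absolute moment at most $\lambda^2/g$. Hence $E_0$ is within $2\lambda^2/g$ of $[a_n,b_n]$. Finally, $\lambda^2/g=o(\lambda_n)$ by \eqref{eq:range}.
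\end{proof}

\section{The Monodromy Matrix}\label{sec:mono}

\subsection{Asymptotics across one well}

We treat the two exponentials in the secondary potential as independent. For $(\mu,\xi,\eta)\in\C^3$, consider
\begin{equation}\label{eq:ode}
u''=(g^2s^2+gw)u,\qquad w(x)=\xi e^{2\pi i\alpha x}+\eta e^{-2\pi i\alpha x}-\mu ,
\end{equation}
and put $w_0=w(0)=\xi+\eta-\mu$. With $\kappa=g/\pi$, we record Cauchy data as
\[
Y(x)=\tfrac12\big(u(x)+\kappa^{-1}u'(x),\ u(x)-\kappa^{-1}u'(x)\big)^\top .
\]
Define the entire function $M(\mu,\xi,\eta)\in\mathrm{SL}(2,\C)$ by $Y(\frac12)=M\,Y(-\frac12)$. We write $W(u,v)=uv'-u'v$ for the Wronskian.

\begin{prop}\label{prop:mono}
Let $\beta=\int_0^{1/2}(1-\cos2\pi\alpha x)s(x)^{-1}dx$. As $g\to\infty$,
\begin{equation}\label{eq:mono}
M(\mu,\xi,\eta)=\sqrt{2\pi}\,e^{S-\beta(\xi+\eta)}(4S)^{w_0/2}
\left(\begin{bmatrix}1/\Gamma\big(\frac{1+w_0}2\big)&0\\0&0\end{bmatrix}+o(1)\right),
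\end{equation}
uniformly for $(\mu,\xi,\eta,\alpha)$ in bounded subsets of $\C^3\times\R$.
\end{prop}

\begin{proof}
We match a WKB solution under the barrier to a parabolic cylinder function in the well. It suffices to consider a sequence $g\to\infty$ along which the parameters converge. For $\sigma\in\{0,1\}$, let $\varphi$ solve \eqref{eq:ode} with $Y(\frac12)=(\sigma,1)^\top$.

\smallskip
\textbf{Step 1: The barrier.} On $(0,\frac12]$ write $\varphi=v_1+v_2$ and $\varphi'=gs(v_1-v_2)$, so that $(v_1,v_2)=(\sigma,1)$ at $x=\frac12$. With $p_\pm=(w\pm s')/(2s)=O(1/s)$, the equation becomes
\[
v_1'=(gs+p_-)v_1+p_+v_2,\qquad v_2'=-(gs+p_+)v_2-p_-v_1 .
\]
The ratio $\rho=v_1/v_2$ satisfies
\[
\rho'=2gs\rho+p_++(p_++p_-)\rho+p_-\rho^2 .
\]
Let $x_0=T/\sqrt g$, where $T$ is large and fixed. On $[x_0,\frac12]$ we have $gs^2\ge4T^2/\pi^2$, so $|\rho|'>0$ whenever $|\rho|=1$. Solving from right to left, we conclude that $v_2\neq0$ and $|\rho|\le1$ on this interval. Since $s$ is increasing there, variation of constants gives
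\[
|\rho(x)|\le e^{-2gs(x)(\frac12-x)}+\frac{C}{gs(x)^2}.
\]
The first term is bounded by a multiple of the second when $x\le\frac14$, and its integral over $[\frac14,\frac12]$ is $O(1/g)$. Therefore
\[
|\rho(x_0)|+\int_{x_0}^{1/2}|p_-\rho|\,dx=O(T^{-2}),\qquad
\log v_2(x_0)=\int_{x_0}^{1/2}(gs+p_+)\,dx+O(T^{-2}),
\]
with constants independent of $T$ and $g$. Up to errors $o(1)$ at fixed $T$,
\[
\int_{x_0}^{1/2}gs=\frac S2-\frac{T^2}2,\qquad
\int_{x_0}^{1/2}\frac{s'}{2s}=\frac12\log\frac{\sqrt g}{\pi T},\qquad
\int_{x_0}^{1/2}\frac{w}{2s}=\frac{w_0}2\log\frac{2\sqrt g}{\pi T}+J_+,
\]
where $J_\pm=\int_0^{1/2}(w(\pm x)-w_0)/(2s(x))\,dx$. Set
\[
\nu=-\frac{1+w_0}2,\qquad
c_\pm=e^{S/2+J_\pm}\Big(\frac{\sqrt g}\pi\Big)^{1/2}\Big(\frac{2\sqrt g}\pi\Big)^{w_0/2},\qquad
f_g(t)=\frac{\varphi(t/\sqrt g)}{c_+}.
\]
We have shown that both $f_g(T)$ and $-f_g'(T)/T$ are of the form
\begin{equation}\label{eq:match}
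T^\nu e^{-T^2/2}\big(1+O(T^{-2})+o(1)\big).
\end{equation}

\smallskip
\textbf{Step 2: The well.} On compact sets, $f_g''=(t^2+w_0+o(1))f_g$. By \eqref{eq:match} for one value of $T$, the functions $f_g$ are precompact in $C^1_{\rm loc}(\R)$. By \eqref{eq:match} for all large $T$, any limit $f$ solves $f''=(t^2+w_0)f$ and satisfies $f(t)\sim t^\nu e^{-t^2/2}$ as $t\to\infty$; here $w_0$ and $\nu$ take their limiting values. This determines the limit: $f(t)=2^{-\nu/2}D_\nu(\sqrt2\,t)$, where $D_\nu$ is the parabolic cylinder function.

Now let $\tilde\varphi$ solve \eqref{eq:ode} with $Y(-\frac12)=(1,\tilde\sigma)^\top$, where $\tilde\sigma\in\{0,1\}$. The same argument applied to $\tilde\varphi(-x)$ shows that $\tilde\varphi(t/\sqrt g)/c_-\to f(-t)$ in $C^1_{\rm loc}$. The Wronskian of $D_\nu(z)$ and $D_\nu(-z)$ is $\sqrt{2\pi}/\Gamma(-\nu)$ \cite[\S12.2]{DLMF}. Hence
\[
W(\varphi,\tilde\varphi)=2^{1-\nu}\sqrt{\pi g}\;c_+c_-\Big(\frac1{\Gamma(-\nu)}+o(1)\Big).
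\]
Evaluating at $x=\frac12$ instead gives $W(\varphi,\tilde\varphi)=2\kappa\,(1,-\sigma)M(1,\tilde\sigma)^\top$. Since $J_++J_-=-\beta(\xi+\eta)$, the number $2^{-\nu}\sqrt{\pi g}\,c_+c_-/\kappa$ is the prefactor in \eqref{eq:mono}. The four choices of $(\sigma,\tilde\sigma)$ now determine the four entries of $M$.
\end{proof}

\subsection{Transfer matrices and reflection symmetry}

Put $\varepsilon=\lambda/(2g)$ and
\[
A_E(\theta)=M\big(E/g,\ \varepsilon e^{2\pi i\theta},\ \varepsilon e^{-2\pi i\theta}\big),\qquad
A_{E,k}(\theta)=A_E(\theta+(k-1)\alpha)\cdots A_E(\theta).
\]
Solutions of $H_\theta u=Eu$ satisfy $Y(k-\frac12)=A_{E,k}(\theta)Y(-\frac12)$. For real $E$ and $\theta$, these matrices belong to $\mathrm{SL}(2,\R)$.

Let $P_k(\theta)=u(k-\frac12)$, where $u$ is the solution with $u(-\frac12)=0$ and $u'(-\frac12)=1$. Constancy of the Wronskian shows that $P_k(\theta)=v(-\frac12)$ for the solution with $v(k-\frac12)=0$ and $v'(k-\frac12)=-1$. The reflection $x\mapsto k-1-x$ exchanges these two initial conditions, and it replaces $\theta$ by $-\theta-(k-1)\alpha$. Consequently
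\begin{equation}\label{eq:even}
Q_k(\theta)=P_k\big(\theta-\tfrac{k-1}2\alpha\big)
\end{equation}
is an even, $1$-periodic, entire function.

\section{Complexified Cocycles and the Lyapunov Exponent}\label{sec:LE}

\subsection{Facts from the global theory}

For $E,y\in\R$, let
\[
L(E,y)=\lim_{k\to\infty}\frac1k\int_\T\log\|A_{E,k}(\theta-iy)\|\,d\theta\ \ge0,
\]
so that $L(E)=L(E,0)$. We use two results of Avila \cite[Theorems 5 and 6]{A15}. First, the even convex function $L(E,\cdot)$ is piecewise affine with slopes in $2\pi\Z$. Second, if it is positive and constant near $y=0$, then the cocycle $(\alpha,A_E)$ is uniformly hyperbolic. By Johnson's theorem \cite{Jo}, uniform hyperbolicity holds exactly when $E\notin\Sigma$. Thus
\begin{equation}\label{eq:regular}
E\in\Sigma\ \text{ and }\ L(E,\cdot)\text{ is constant near }0\quad\Longrightarrow\quad L(E)=0 .
\end{equation}
An energy $E\in\Sigma$ is called \emph{supercritical} if $L(E)>0$, and \emph{subcritical} if $L(E,\cdot)$ vanishes near $0$.

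\subsection{The low bands}

\begin{prop}\label{prop:low}
Let $n<N$. For large $g$ there is a real-analytic function $\ell_n(E,\lambda)$ such that, uniformly for $E\in I_n$ and $\lambda$ as in \eqref{eq:range},
\begin{equation}\label{eq:ell}
\ell_n=\log\frac\lambda{\lambda_n}+o(1),\qquad
\partial_E\ell_n=-\frac{\log g+O(1)}{2g},\qquad
\lambda\,\partial_\lambda\ell_n=1+o(1),
\end{equation}
and the following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $E\in I_n$ and $\frac34<\varepsilon e^{2\pi y}<\frac54$, then, uniformly in $\theta\in\T$,
\[
\lim_{k\to\infty}\frac1k\log|P_k(\theta-iy)|=L(E,y)=\ell_n+2\pi y .
\]
\item If $E\in\Sigma_n$, then $L(E)=\max\{\ell_n,0\}$. If moreover $\ell_n<0$, then $E$ is subcritical.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu_n=2n+1$. We consider $M(\mu,\xi,\omega/\xi)$ on the complex domain
\[
\mathcal D=\big\{(\mu,\xi,\omega):\ |\mu-\mu_n|<\tfrac12,\ \ \tfrac34<|\xi|<\tfrac54,\ \ |\omega|<\tfrac1{16}\big\}.
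\]
It equals $A_E(\theta-iy)$ when $\mu=E/g$, $\xi=\varepsilon e^{2\pi y}e^{2\pi i\theta}$ and $\omega=\varepsilon^2$. On $\mathcal D$, the variable $z=\mu-\xi-\omega/\xi=-w_0$ satisfies $\frac16<|z-\mu_n|<\frac{11}6$. Write
\[
1/\Gamma\big(\tfrac{1-z}2\big)=(z-\mu_n)G(z).
\]
Then $G$ has no zeros in $|z-\mu_n|<2$, and $|G(\mu_n)|=n!/2$. Denote the prefactor in \eqref{eq:mono} by $c$. Proposition~\ref{prop:mono} gives
\[
M=c\,(z-\mu_n)G(z)\begin{bmatrix}1+r_{11}&r_{12}\\r_{21}&r_{22}\end{bmatrix},
\]
where the $r_{ij}$ are holomorphic and tend to zero uniformly on $\mathcal D$.

This matrix acts on the slopes of vectors $(1,m)^\top$ by $m\mapsto(r_{21}+r_{22}m)/(1+r_{11}+r_{12}m)$. For large $g$ this is a $\frac12$-contraction from $\{|m|\le1\}$ into $\{|m|\le\frac12\}$. By the contraction principle, there is a holomorphic field of slopes $m(\mu,\xi,\omega)$ on $\mathcal D$ that is invariant over the rotation $\xi\mapsto e^{2\pi i\alpha}\xi$. The multiplier along this field is $-c\,\xi e^{h}$, where
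\[
h=\log G(z)+\log\Big(1-\frac{\mu-\mu_n-\omega/\xi}{\xi}\Big)+\log(1+r_{11}+r_{12}m).
\]
The fraction has modulus less than $\frac79$. So $h$ is holomorphic on $\mathcal D$ and bounded uniformly in $g$.

Let $h_0(\mu,\omega)$ be the mean of $h$ over a circle $|\xi|=\mathrm{const}$; it does not depend on the radius. At $\omega=0$, the first term of $h$ is holomorphic inside the circle, while the second is holomorphic outside and vanishes at infinity. Hence $h_0(\mu,0)=\log G(\mu)+o(1)$. For real $\mu$, the mean of $\log|c|$ is $S+\frac12\log2\pi-\frac\mu2\log4S$. By \eqref{eq:defs}, the mean of $\log|c\,\xi e^h|$ is therefore $\ell_n+2\pi y$, where
\[
\ell_n(E,\lambda)=\log\frac\lambda{\lambda_n}-\frac{E-\mu_ng}{2g}\log4S+\Re h_0(E/g,\varepsilon^2)-\log\frac{n!}2 .
\]
Cauchy's estimates bound the derivatives of $h_0$ near $(\mu_n,0)$ uniformly in $g$. Since $|E/g-\mu_n|\le g^{-1/2}$ on $I_n$ and $\varepsilon\to0$, this proves \eqref{eq:ell}.

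Under iteration, every slope in the closed unit disk approaches the invariant field exponentially fast. By unique ergodicity, every nonzero vector with such a slope grows at the rate $\ell_n+2\pi y$, uniformly in $\theta$. These vectors span $\C^2$, so this rate is $L(E,y)$. The initial vector defining $P_k$ has slope $-1$. Its iterates have slopes of modulus at most $\frac12$, and $P_k$ is the sum of the two components of the $k$-th iterate. This proves (a).

Let $y_*>0$ be defined by $\varepsilon e^{2\pi y_*}=1$. By (a), the slope of $L(E,\cdot)$ at $y_*$ is $2\pi$. By convexity and quantization, the only possible slopes on $(0,y_*)$ are $0$ and $2\pi$. Therefore
\[
L(E,y)=\max\{L(E),\ \ell_n+2\pi y\},\qquad 0\le y\le y_* .
\]
Either $L(E)=\ell_n$, or else $L(E)>\ell_n$ and $L(E,\cdot)$ is constant near $0$. In the second case, \eqref{eq:regular} shows that $E$ is subcritical if it belongs to $\Sigma$. This proves (b).
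\end{proof}

\subsection{The rest of the spectrum}

The remaining energies include the top of the barrier and the whole region above it. We handle them together by comparison with the periodic operator. Let $\Delta(z)$ be the trace of the monodromy matrix of $H^0u=zu$, and let $\gamma(z)$ be the logarithm of its spectral radius.

\begin{lemma}\label{lem:compare}
Let $E_0\in\R$ and $\delta>0$, and let $q:\R\to\C$ be continuous with $|q|\le\delta$. Every solution of $(H^0+q)u=E_0u$ satisfies $|u(x)|+|u'(x)|\le Ce^{3\gamma(E_0+i\delta)x}$ for $x\ge0$.
\end{lemma}

\begin{proof}
Put $\gamma=\gamma(E_0+i\delta)>0$. Let $\psi$ be the Floquet solution of $H^0\psi=(E_0+i\delta)\psi$ whose multiplier has modulus $e^\gamma$, and let $F(x)=\int_{-\infty}^x|\psi|^2\asymp e^{2\gamma x}$. Then $W(\psi,\bar\psi)=2i\delta F$. Writing $W_1=W(u,\psi)$ and $W_2=W(u,\bar\psi)$, we have
\begin{equation}\label{eq:expand}
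2i\delta Fu=W_2\psi-W_1\bar\psi,\qquad 2i\delta Fu'=W_2\psi'-W_1\bar\psi'.
\end{equation}
The differential equations give $|W_j'|\le2\delta|u||\psi|$. Hence $Z=|W_1|+|W_2|$ satisfies
\[
Z'\le4\delta|u||\psi|\le2ZF'/F
\]
almost everywhere. It follows that $Z\le CF^2$ for $x\ge0$, and \eqref{eq:expand} gives the claim.
\end{proof}

\begin{lemma}\label{lem:disc}
If $\Re z\ge2Ng$ and $|\Im z|\le1$, then $|\Delta(z)|\le C_N\,g^{4-N}e^S$.
\end{lemma}

\begin{proof}
Let $U=g^2s^2-\Re z$ and $p=(|U|+1)^{1/2}$. For a nonzero solution of $H^0u=zu$, put $\mathcal E=p^2|u|^2+|u'|^2$. Then
\[
\mathcal E'=(p^2)'|u|^2+2\Re\big[(p^2+g^2s^2-z)\,u\,\overline{u'}\big].
\]
Since $|p^2+g^2s^2-z|\le2U_++2$ and $2|uu'|\le\mathcal E/p$, we obtain
\[
(\log\mathcal E)'\le|(\log p^2)'|+2\sqrt{U_+}+2 .
\]
On $[-\frac12,\frac12]$ the function $p^2\ge1$ has at most four intervals of monotonicity, and its oscillation is at most $g^2$. So the total variation of $\log p^2$ is at most $4\log(1+g^2)$. As $p(-\frac12)=p(\frac12)$, we may use the same norm $\sqrt{\mathcal E}$ at both endpoints, which gives
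\[
|\Delta(z)|\le Cg^4\exp\int_{-1/2}^{1/2}\sqrt{U_+}\,dx .
\]
We always have $\sqrt{U_+}\le g|s|$. For $\pi\sqrt{N/(2g)}\le|x|\le\frac12$ we have $gs^2\ge2N$, and then $\sqrt{U_+}\le g|s|-N/|s|\le g|s|-N/|x|$. The integral is thus at most $S-N\log g+C_N$.
\end{proof}

\begin{prop}\label{prop:high}
For large $g$, every $E\in\Sigma$ with $E\ge(2N+1)g-\sqrt g$ is subcritical.
\end{prop}

\begin{proof}
Choose $E_0\in\sigma(H^0)$ with $|E-E_0|\le\lambda$, and let $\delta=(1+\cosh2\pi)\lambda$. Lemma~\ref{lem:disc} and Cauchy's estimate give
\[
|\Delta(E_0+i\delta)|\le2+C\delta g^{4-N}e^S\le2+Cg^{K+4-N}\le3 .
\]
Hence $\gamma(E_0+i\delta)\le\log4$. Applying Lemma~\ref{lem:compare} with $q(x)=\lambda\cos2\pi(\alpha x+\theta-i)+E_0-E$, we find
\[
L(E,1)\le3\log4<2\pi .
\]
By convexity, the right derivative of $L(E,\cdot)$ at $0$ lies in $[0,2\pi)$, so it vanishes by quantization. Now apply \eqref{eq:regular}.
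\end{proof}

\subsection{Location of the edge}

Define $\ell$ on $I=I_0\cup\dots\cup I_{N-1}$ by $\ell(E)=\ell_n(E,\lambda)$ for $E\in I_n$. By \eqref{eq:ell}, it is strictly decreasing on each $I_n$. Moreover, for $E\in I_n$ and $E'\in I_{n+1}$,
\[
\ell(E)-\ell(E')=\log\frac{4S}{n+1}+o(1)>0 .
\]
So $\ell$ is strictly decreasing on all of $I$. It is negative on $I_{N-1}$ by \eqref{eq:range}. We may therefore set
\begin{equation}\label{eq:Ec}
E_c=\min\{E\in I:\ell(E)\le0\}.
\end{equation}
Together with \eqref{eq:cover}, Propositions~\ref{prop:low} and~\ref{prop:high} give the following.

\begin{coro}\label{cor:split}
Every $E\in\Sigma$ with $E<E_c$ is supercritical, and every $E\in\Sigma$ with $E>E_c$ is subcritical.
\end{coro}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
By \eqref{eq:ell}, we have $\partial_\lambda\ell_n>1>|\partial_E\ell_n|$. Since $a_n$ and $b_n$ are $1$-Lipschitz, the continuous functions
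\[
\lambda\mapsto\ell_n(a_n(\lambda),\lambda)\qquad\text{and}\qquad\lambda\mapsto\ell_n(b_n(\lambda),\lambda)
\]
are strictly increasing. Both equal $\log(\lambda/\lambda_n)+o(1)$, and the first is larger than the second. They therefore have unique zeros $\lambda_n^-<\lambda_n^+$, both of the form $(1+o(1))\lambda_n$. Statement (a) follows from \eqref{eq:Ec}. For $\lambda_n^-\le\lambda\le\lambda_n^+$, the energy $E_c$ is the unique zero of $\ell_n(\cdot,\lambda)$, and it lies strictly between $a_n$ and $b_n$ if $\lambda\ne\lambda_n^\pm$. Statement (b) then follows from Proposition~\ref{prop:low}.

The function $\ell_n$ vanishes at $(a_n(\lambda_n^-),\lambda_n^-)$ and at $(b_n(\lambda_n^+),\lambda_n^+)$. By the mean value theorem and \eqref{eq:ell},
\[
\frac{\lambda_n^+-\lambda_n^-}{\lambda_n}=(1+o(1))\,\frac{\log g}{2g}\,\big(b_n(\lambda_n^+)-a_n(\lambda_n^-)\big).
\]
By Lemma~\ref{lem:hull} and \eqref{eq:bands}, the last difference lies between $(2-o(1))\lambda_n$ and $(4+o(1))\lambda_n$. This proves \eqref{eq:width}.

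For (c), recall that $\cN_\lambda$ is continuous in $E$ and that
\[
\cN_\lambda(E-|\lambda-\lambda'|)\le\cN_{\lambda'}(E)\le\cN_\lambda(E+|\lambda-\lambda'|).
\]
Thus $\lambda\mapsto\cN_\lambda(E_c(\lambda))$ is continuous on $[\lambda_n^-,\lambda_n^+]$. Comparison with $H^0$ in the gaps adjacent to $B_n$ shows that its values at the endpoints are $n$ and $n+1$. On the closure of any spectral gap, $\cN_\lambda$ takes a value in the countable set $\Z+\alpha\Z$ \cite{JM}. Each value in $(n,n+1)\setminus(\Z+\alpha\Z)$ therefore yields a coupling as in (c).
\end{proof}

\section{Localization Below the Edge}\label{sec:loc}

We follow the interpolation method of Jitomirskaya \cite{J}. For the almost Mathieu operator, the analogue of $Q_k$ is a trigonometric polynomial of degree $k$. Han and Schlag \cite{HS} showed, for discrete operators with even potentials, that acceleration one can replace this property. Here Proposition~\ref{prop:low}(a) allows us simply to truncate the Fourier series of $Q_k$.

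In this section $g$ and $\lambda$ are fixed, and error terms refer to the limit $k\to\infty$. Call $\theta$ \emph{non-resonant} if there are $c,\tau>0$ such that
\begin{equation}\label{eq:nonres}
\|2\theta+j\alpha\|_\T\ge c(1+|j|)^{-\tau}\qquad\text{for all }j\in\Z .
\end{equation}
Almost every $\theta$ is non-resonant. Fix $E\in\Sigma$ with $E<E_c$. Then $E\in\Sigma_n$ for some $n<N$, and $L:=L(E)=\ell_n>0$.

\begin{lemma}\label{lem:trunc}
We have $\max_\T|Q_k|\ge e^{kL-o(k)}$. For large $k$ and every integer $d\ge3k/2$, there is a polynomial $R$ of degree at most $d$ such that
\[
\max_{x\in\T}|Q_k(x)-R(\cos2\pi x)|\le e^{k(L-1)} .
\]
\end{lemma}

\begin{proof}
Define $y_1<y_*$ by $\varepsilon e^{2\pi y_1}=\frac45$ and $\varepsilon e^{2\pi y_*}=1$. Since $g$ is large, $y_1>1$. The function $\Phi_k(y)=\log\max_{x\in\T}|Q_k(x-iy)|$ is convex. By Proposition~\ref{prop:low}(a), it equals $k(L+2\pi y)+o(k)$ at both $y_1$ and $y_*$. Extrapolating to $y=0$ gives $\Phi_k(0)\ge kL-o(k)$.

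Since $Q_k$ is even, shifting the contour gives $|\widehat Q_k(j)|\le e^{\Phi_k(y_*)-2\pi y_*|j|}$. The sum of these bounds over $|j|>d$ is at most $e^{k(L-\pi y_*)+o(k)}$. The terms with $|j|\le d$ form a polynomial in $\cos2\pi x$.
\end{proof}

For an integer $m$ with $|m|$ large, set
\[
k=8\lfloor|m|/8\rfloor,\qquad J=\big[-\tfrac{7k}8,-\tfrac k8\big]\cap\Z,\qquad\mathcal J=J\cup(m+J),\qquad\theta_j=\theta+\big(j+\tfrac{k-1}2\big)\alpha .
\]
The union is disjoint, so $\mathcal J$ has $d+1$ elements, where $d=\frac{3k}2+1$. By \eqref{eq:even}, $Q_k(\theta_j)=P_k(\theta+j\alpha)$. The following estimate is of a standard type \cite{J}; a proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:nodes}
If $\alpha\in\DC$ and $\theta$ is non-resonant, then the numbers $\cos2\pi\theta_j$, $j\in\mathcal J$, are distinct, and
\[
\max_{x\in\T}\ \max_{i\in\mathcal J}\ \prod_{j\in\mathcal J\setminus\{i\}}\left|\frac{\cos2\pi x-\cos2\pi\theta_j}{\cos2\pi\theta_i-\cos2\pi\theta_j}\right|\le e^{o(k)} .
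\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\theta$ be non-resonant. Spectrally almost every energy admits a nonzero polynomially bounded solution $u$ of $H_\theta u=Eu$ \cite[Section C.5]{S82}. It suffices to show that such a solution decays exponentially when $E\in\Sigma$ and $E<E_c$. Write $Y_m=Y(m-\frac12)\neq0$ for its Cauchy data.

Consider the interval $[x_-,x_+]=[j-\frac12,j+k-\frac12]$. Let $\varphi_\pm$ be the solutions with $\varphi_\pm(x_\pm)=0$ and $\varphi_\pm'(x_\pm)=\mp1$. Expanding by Wronskians gives
\begin{equation}\label{eq:poisson}
P_k(\theta+j\alpha)\,u=u(x_-)\varphi_++u(x_+)\varphi_- .
\end{equation}
By unique ergodicity \cite{F}, for each $\delta>0$ there is $C_\delta$ such that $\|A_{E,l}(x)^{\pm1}\|\le C_\delta e^{(L+\delta)l}$ for all $l\ge1$ and $x\in\T$. For $j\in J$, take Cauchy data in \eqref{eq:poisson} at $-\frac12$. For $j\in m+J$, take them at $m-\frac12$. In each case the point is at distance at most $7k/8$ from both ends of the interval. Since $u$ is polynomially bounded and $Y_0\ne0$, we obtain
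\[
\max_{j\in\mathcal J}|Q_k(\theta_j)|\le e^{7kL/8+o(k)}\big(1+\|Y_m\|^{-1}\big).
\]
Now apply Lagrange interpolation at the nodes $\cos2\pi\theta_j$ to the polynomial $R$ of Lemma~\ref{lem:trunc}. With Lemma~\ref{lem:nodes}, this yields
\[
e^{kL-o(k)}\le\max_\T|Q_k|\le e^{o(k)}\Big(e^{7kL/8}\big(1+\|Y_m\|^{-1}\big)+e^{k(L-1)}\Big).
\]
As $L>0$, this forces $\|Y_m\|\le e^{-kL/8+o(k)}$. Hence $u$ decays exponentially in both directions.
\end{proof}

\section{Absolutely Continuous Spectrum Above the Edge}\label{sec:ac}

We use two known results about analytic $\mathrm{SL}(2,\R)$ cocycles over a rotation $\alpha\in\DC$.
\begin{enumerate}[label={\rm(\roman*)}]
\item A subcritical cocycle is almost reducible: it has analytic conjugates that converge to a constant, uniformly on a fixed strip (Avila \cite{A23}).
\item A cocycle that is sufficiently close to a given constant on a given strip is analytically conjugate to a constant, provided that its fibered rotation number $\varrho$ is non-resonant in the sense of \eqref{eq:nonres}. The required closeness does not depend on $\varrho$ (Eliasson \cite{E}; see \cite{HA} for discrete time).
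\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The cocycle $(\alpha,A_E)$ is homotopic to a constant, and its fibered rotation number is $\pm\cN(E)/2$ modulo $1$ \cite{JM}. Let $\mathcal B$ consist of $E_c$ and all energies for which $\cN(E)/2$ fails to be non-resonant. Since $\cN$ is continuous, it pushes the measure $d\cN$ forward to Lebesgue measure. Hence $d\cN(\mathcal B)=0$. If $\chi_j$ is the indicator function of $[j,j+1]$, then
\[
\int_\T\operatorname{Tr}\big(\chi_j\mathbf 1_{\mathcal B}(H_\theta)\chi_j\big)\,d\theta=d\cN(\mathcal B)=0\qquad\text{for all }j\in\Z .
\]
Thus $\mathbf 1_{\mathcal B}(H_\theta)=0$ for almost every $\theta$.

Let $E\in\Sigma\cap[E_c,\infty)$ with $E\notin\mathcal B$. By Corollary~\ref{cor:split}, $E$ is subcritical. A conjugation changes $2\varrho$ by an element of $\Z+\alpha\Z$, which preserves non-resonance. By (i) and (ii), the cocycle is therefore conjugate to a constant matrix. This matrix is elliptic, because $2\varrho\notin\Z+\alpha\Z$. It follows that all solutions of $H_\theta u=Eu$ are bounded together with their derivatives, so none is subordinate at either end of the line. The singular part of the spectral measure gives no weight to such energies \cite{G,S96}. This completes the proof.
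\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:nodes}}\label{app}

Let $f(x)=\log|2\sin\pi x|$. Then $\int_\T f=0$ and
\[
\log|2\cos2\pi x-2\cos2\pi x'|=f(x+x')+f(x-x').
\]
For distinct $i,j\in\mathcal J$ we have $\theta_i-\theta_j=(i-j)\alpha$ and $\theta_i+\theta_j=2\theta+(i+j+k-1)\alpha$, and all the integers involved are $O(k)$. The arithmetic assumptions therefore give a constant $C$ such that $f(\theta_i\pm\theta_j)\ge-C\log k$. In particular, the nodes are distinct.

Put $f_k=\max\{f,-C\log k\}$. This function has total variation $O(\log k)$ and integral $o(1)$. The set $\mathcal J$ consists of two intervals, each with $\frac{3k}4+1$ elements. Since $\alpha\in\DC$, there is $\sigma>0$ such that every orbit segment of this length has discrepancy $O(k^{-\sigma})$ \cite[Chapter 2, Section 3]{KN}. Koksma's inequality \cite[Chapter 2, Section 5]{KN} gives
\[
\sum_{j\in\mathcal J}f_k(x\pm\theta_j)=o(k)
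\]
uniformly in $x$. Omitting the term $j=i$ changes these sums by $O(\log k)$. For the numerator in the lemma, use $f\le f_k$. For the denominator, use $f(\theta_i\pm\theta_j)=f_k(\theta_i\pm\theta_j)$. The logarithm of the quotient is thus at most $o(k)$. \qed

\end{document}
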